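\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\tr}{^{\rm T}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{{\cal Y}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}

\begin{document}

\begin{center}
{\LARGE\bf Learning Sum-Product Networks of\\[4pt]
Bounded Depth in Quasi-Polynomial Time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\Large\bf Abstract}\end{center}
We study the estimation of a multivariate categorical distribution generated by a sum-product network with given architecture and arbitrary unknown parameters. For a network of size $s$ with $\Delta$ layers of products, we give an algorithm that attains $L_1$ error $\eps$ from independent observations in time $\exp[\{C\Delta^2\log(s/\eps)\}^{\Delta+1}]$. This is quasi-polynomial at every fixed depth. No rank, separation or minimum weight condition is needed, and the data may be contaminated. The method replaces each product in the network by a Tucker factorization with a sparse core, whose baseline factors are transition probabilities of a fitted higher order Markov chain. A matching lower bound shows that the power $\Delta+1$ is optimal among statistical query algorithms. The result covers latent tree models of bounded height with arbitrary, possibly singular, transition matrices.

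\bigskip
\noindent\underline{\bf Some Key Words}: Density estimation, Hierarchical tensor factorization, Latent tree models, Probabilistic circuits, Statistical queries.

\medskip
\noindent\underline{\bf Short Title}: Learning Sum-Product Networks

\section{Introduction}

Let $y=(y_1,\dots,y_n)$ be a vector of categorical variables with $b\ge2$ levels each. A sum-product network \citep{darwiche,poon} specifies the law of $y$ through a rooted directed acyclic graph. Every node $v$ has a nonempty scope $S_v\subseteq\{1,\dots,n\}$ and a distribution $p_v$ for the variables in that scope. A leaf carries an arbitrary distribution for one variable. Every other node is a sum or a product of its children $u$,
\[
p_v=\sum_u a_{vu}\,p_u \qquad\text{or}\qquad p_v=\bigotimes_u p_u .
\]
At a sum node, the children have scope $S_v$ and the weights $a_{vu}$ form a probability vector. At a product node, the scopes of the children partition $S_v$. The root has full scope, and its distribution $P_0$ is the law of $y$.

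The graph, node types and scopes make up the \emph{architecture}, which we take as given. Weights may vanish, so it is enough to know an architecture that contains the true one. The \emph{size} $s$ is a common upper bound on $b$ and on the numbers of nodes and edges. The \emph{depth} $\Delta\ge1$ is the largest number of product nodes on a directed path. Nodes may have any number of children. We assume that sums and products alternate along paths, which can be arranged at polynomial cost in size by merging adjacent nodes of the same type.

Such a network has polynomially many parameters, whereas a general distribution has $b^n-1$. The problem is to exploit this economy computationally. Searching a grid of parameter values takes exponential time, and so does tabulating $y$.

In practice the parameters are fitted by EM or related ascent methods \citep{poon,zhao}. The likelihood is not concave, and these methods have no guarantee of approaching $P_0$. \citet{adenali} showed that, for tree structured networks with given architecture, a sample size nearly linear in the number of parameters suffices. Their estimator relies on an exponential search.

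Spectral methods are efficient for latent trees and related models \citep{mossel,anandkumar}. They require certain parameter matrices to have full rank, and their cost grows with the inverse singular values. \citet{cryan} avoided such conditions for trees with two states. \citet{mossel} showed that, with more states and unbounded depth, singular models contain the problem of learning parity with noise. \citet{liu} removed conditioning assumptions for low rank sequence models, but their learner must be able to request samples from conditional distributions of its choice.

Worst case guarantees from ordinary samples are also available for mixtures of $k$ product distributions, which are networks of depth one. For binary variables and fixed $k$, \citet{feldman} obtained time $(n/\eps)^{O(k^3)}$ and \citet{chen} obtained $(n/\eps)^{O(k^2)}$. Bounds for mixtures do not transfer to deeper networks, because a network of depth two can require exponentially many mixture components. To our knowledge, no subexponential algorithm for arbitrary parameters was known at any depth $\Delta\ge2$.

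This article solves that problem. At every fixed depth we learn $P_0$ in quasi-polynomial time, and we show that the running time cannot be improved by statistical query algorithms, apart from a constant factor in the exponent. The result is a counterpart for probabilistic circuits of the theorem of \citet{linial} on Boolean circuits of bounded depth. Our factorization resembles the conditional tensor factorization by which \citet{sarkar} represent higher order Markov chains.

Section 2 introduces the factorization and states the main theorem. Section 3 gives the algorithm, and Section 4 the lower bound. Section 5 treats two classes of latent variable models, and Section 6 lists limitations. All proofs are in the Appendix.

\section{Model Specification}

\subsection{Review of Tensor Factorizations}

A PARAFAC factorization writes a tensor as a sum of rank one tensors indexed by a single label. The factorization of \citet{tucker}, also called HOSVD, gives each mode its own label:
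\begin{equation}\label{eq:tucker}
g(x_1,\dots,x_m)=\sum_{h_1,\dots,h_m}\lambda_{h_1,\dots,h_m}\prod_{j=1}^m\psi^{(j)}_{h_j}(x_j).
\end{equation}
Once the factors $\psi^{(j)}_h$ are fixed, $g$ is linear in the core $\lambda$. Nesting such factorizations gives hierarchical tensor formats \citep{hackbusch}, whose relation to arithmetic circuits is described by \citet{cohen}.

Building on \citet{yang}, \citet{sarkar} applied (\ref{eq:tucker}) to the transition probabilities of a higher order Markov chain, with one mode per lag. A lag that has only a trivial label drops out of the core. The core is therefore small when few modes are active, while interactions among the active modes remain unrestricted. Our factorization has a similar property. In our version the core may be signed, the active modes may differ from one entry of the core to another, and the trivial factors are learned from the data.

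A single PARAFAC factorization cannot replace a network. For example, $n/2$ independent pairs of equal fair bits form a network of depth two and size $O(n)$. Arranged as a matrix, with the first members of the pairs indexing the rows, this distribution is $2^{-n/2}I$. The entrywise $L_1$ norm dominates the nuclear norm, so every approximation of rank $k$ has $L_1$ error at least $1-k2^{-n/2}$.

\subsection{Networks via Sparse Tucker Factorizations}

For functions on a finite set $\Y$, with $\nu>0$, write
\[
\|g\|_1=\sum_x|g(x)|,\qquad \|g\|_\nu^2=\sum_x\frac{g(x)^2}{\nu(x)} .
\]
The second norm is multiplicative over tensor products and decreases as $\nu$ increases. By the Cauchy--Schwarz inequality, $\|g\|_1^2\le\|\nu\|_1\|g\|_\nu^2$. The Euclidean norm of a vector is written $|\cdot|$.

A \emph{frame} on $\Y$ is a pair $(\nu,\Phi)$, where $\nu>0$, $\|\nu\|_1\le1$ and $\Phi:\Y\to\mathbb R^D$. It \emph{$(N,\delta)$-covers} a distribution $p$ if
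\[
\|p\|_\nu^2\le N\qquad\text{and}\qquad \|p-c\tr\Phi\|_\nu\le\delta\ \text{ for some } |c|\le1 .
\]
The distributions at internal nodes need not be identifiable, and we never estimate them. We only construct frames that cover them. Coefficients are estimated once, at the root.

Sum nodes are easy to handle, since a mixture is linear in its components. Consider a product node $p=p_1\otimes\dots\otimes p_m$. We call the scopes of its children \emph{blocks}, and write $x_j\in\Y_j$ for the value of block $j$. The sets $\Y_j$ may be exponentially large. Suppose that frames $(\nu_j,\Phi_j)$, of dimensions $D_j$, have been built for the children.

An \emph{anchor} on the first $t$ blocks is a function $q=q_1\otimes\dots\otimes q_t$ with
\begin{equation}\label{eq:anchor}
\|q_j\|_1\le1,\qquad \nu_j/(8m)\le q_j\le mR\,\nu_j ,
\end{equation}
where $R$ is specified in Section 3. Given an anchor, take the trivial factor $\psi_0^{(j)}=q_j$, and let $\psi^{(j)}_1,\dots,\psi^{(j)}_{D_j}$ be the coordinates of $\Phi_j$. For an integer $d$, define
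\begin{equation}\label{eq:sparse}
\Psi_q(x)=\Big(\prod_{j=1}^t\psi^{(j)}_{h_j}(x_j)\ :\ h_j\ne0\text{ for at most $d$ indices }j\Big).
\end{equation}
The functions $\lambda\tr\Psi_q$ are the factorizations (\ref{eq:tucker}) in which each nonzero entry of the core has at most $d$ active modes. We show that they approximate $p$ with $d$ only logarithmic in $\|p\|_q$. We also show how to find a short list of anchors, one of which makes $\|p\|_q$ polynomially bounded. Repeating this through the network gives the main result.

Running times count comparisons, arithmetic operations and square roots on real numbers, and draws of uniform random numbers.

\begin{Thm}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $P_0$ be generated by a sum-product network of size $s$ and depth $\Delta$. Let the observations be independent with law $P=(1-\eta)P_0+\eta Q$, where $0\le\eta\le1/2$ and $Q$ is any distribution. For $0<\eps<1/2$, put
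\[
T=\exp\big[\{C\Delta^2\log(s/\eps)\}^{\Delta+1}\big].
\]
Given the architecture and $\eps$, the algorithm of Section 3 uses at most $T$ observations and $T$ operations. With probability at least $1-\eps$, it returns a positive function $\wh P$ and a sampler such that both $\wh P$ and the law of the sampler are within $L_1$ distance $\eps+10\sqrt\eta$ of $P_0$. An evaluation of $\wh P$, or a run of the sampler, costs at most $T$ operations. The observations serve only to estimate at most $T$ expectations of functions bounded by $1$, each to within $1/T$.
\end{Thm}

The usual learning problem is the case $\eta=0$. Appendix A proves the error bound, and Appendix B the bounds on cost.

Two earlier algorithms are close to ours in design. \citet{gatmiry} learn Gaussian mixtures by polynomial approximation around a list of warm starts, which they renew from the fitted model. \citet{bakshi} find the closest product state to a quantum state by extending a list of candidates one site at a time and expanding to low degree around each candidate. Our lists of anchors follow these ideas.

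The additional difficulty in a network is that each factor $p_j$ is known only to lie near a large linear space. We therefore need an approximation that is linear in each factor, and anchors that are close to $p$ in the strong norm $\|\cdot\|_q$. Moreover, the error must not be multiplied by the dimension of a frame at any step, since that dimension grows with $d$ much faster than the error falls. The reweighting routine of Section 3.1 and the renewal step of Section 3.2 meet these requirements.

\section{Estimation and Inference}

We use the constants
\begin{gather*}
\eps_0=\eps/25,\qquad \theta=\eps_0^2/s,\qquad w=\theta^{\Delta+1}/4,\qquad K=5\cdot10^5/w^2,\qquad N_1=3300K,\\
M=\lceil128K^4\log(4s/\eps)\rceil,\qquad R=sMN_1,\qquad d=\lceil2\log_2(R^{9\Delta}/\eps_0)\rceil .
\end{gather*}
Thus $\log R=O\{\Delta\log(s/\eps)\}$ and $d=O\{\Delta^2\log(s/\eps)\}$. When we work on a subset of the variables, $P$ denotes the corresponding marginal law of the data.

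Sums over large sets are computed by Monte Carlo. A \emph{weighted draw} for a positive function $\phi$ is a random pair $(X,W)$, with $W\ge0$, such that $E\{W\zeta(X)\}=\sum_x\phi(x)\zeta(x)$ for every function $\zeta$. It is \emph{regular} if $EW^2\le2\|\phi\|_1^2$. Appendix B explains how all the draws and estimates below are obtained.

\subsection{Reweighting a Frame}

The following routine takes a frame $(\nu,\Phi)$ and $\tau\in(0,1]$. It enlarges $\nu$ to a function $f$ until no ratio $c\tr\Phi/f$ has a much larger second moment under $P$ than under $f$. Put $\Phi'=\tau^{-1/2}\Phi$, and let $B\ge1$ satisfy $|\Phi'|\le B\nu$. Starting from $\sigma=0$, repeat these steps.

\begin{enumerate}
\item[R1.] Set $f=\nu+\sigma$. Compute symmetric estimates $\wh A$ and $\wh H$, with error at most $1$ in spectral norm, of
\[
A=\sum_xP\,\Phi'(\Phi')\tr/f^2,\qquad H=\sum_x\Phi'(\Phi')\tr/f .
\]
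\item[R2.] If $2\wh H+5I-\wh A$ is positive semidefinite, return $f$. Otherwise find a unit vector $c$ with $c\tr\wh Ac>2c\tr\wh Hc+5$. Symmetric Gaussian elimination performs both tasks.
\item[R3.] With $a=c\tr\wh Hc+2$ and $\sigma'=(c\tr\Phi')^2/(af)$, replace $\sigma$ by $\sigma+(\sigma'-\sigma)/(2B^4)$.
\end{enumerate}

The check in R2 is modeled on spectral filters in robust estimation \citep{diakonikolas}. The update is a greedy likelihood step in the manner of \citet{li}.

\subsection{Computation of the Frames}

Frames are built from the leaves to the root. At a leaf, $\nu$ is uniform and $\Phi$ is the vector of the $b$ category indicators. At a sum node, $\nu$ is the average of the children's functions $\nu_u$, and $\Phi$ is the concatenation of their vectors $\Phi_u$.

At a product node with $m$ blocks, a list $\cL$ of $M$ anchors defines the frame
\[
\cF(\cL)=\Big(\frac1M\sum_{q\in\cL}q,\ \ R^2(6m)^d\,(\Psi_q)_{q\in\cL}\Big).
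\]
Let $\cL_0$ consist of $M$ copies of the empty product. For $t=1,\dots,m$, carry out the following stage.

\begin{enumerate}
\item Append the factor $q_t=\nu_t$ to every anchor in $\cL_{t-1}$, and form the frame of the resulting list.
\item Reweight this frame with $\tau=1$, obtaining $f$.
\item Generate $M$ independent regular draws for $f$, and discard their weights.
\item Regard $f/\|f\|_1$ as a Markov chain of full order across the blocks. For each drawn point $x$, its transition probabilities along $x$ are
\[
q_j^x(z)=f(x_j=z\mid x_1,\dots,x_{j-1}),\qquad z\in\Y_j,\quad j\le t .
\]
With $\alpha=1+1/m$, construct functions $\wh q_j$ satisfying $\alpha^{-2}q^x_j\le\wh q_j\le\alpha^2q_j^x$. Put
\begin{equation}\label{eq:renew}
q_j=\min\{\alpha^{-3}(\wh q_j+\nu_j/m),\ mR\,\nu_j\}.
\end{equation}
The $M$ products $q_1\otimes\dots\otimes q_t$ form $\cL_t$.
\end{enumerate}
The node receives the frame $\cF(\cL_m)$. The functions (\ref{eq:renew}) satisfy (\ref{eq:anchor}), because $\alpha^2+1/m\le\alpha^3\le8$.

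Step 1 can make the best anchor worse by a polynomial factor. Steps 2--4 restore a bound that depends only on $w$, so these losses do not accumulate over the blocks.

\subsection{The Final Estimate}

Let $(\nu,\Phi)$ be the frame at the root, with $|\Phi|\le B\nu$. Reweight it with $\tau=\eps_0^2$ to obtain $f$. Define the ridge regression coefficient
\begin{equation}\label{eq:ridge}
c^\circ=\Big(\sum_x\Phi\Phi\tr/f+\tau I\Big)^{-1}\sum_xP\,\Phi/f .
\end{equation}
By estimating the two sums, compute $\wh c$ with $|\wh c-c^\circ|\le\eps_0/B$. Return
\[
\wh P=\max(\wh c\,\tr\Phi,0)+\eps_0\nu .
\]
The sampler returns the point $X$ of a weighted draw for $\wh P$ with ${\rm var}(W)\le\eps_0^2\|\wh P\|_1^2$.

\section{A Matching Lower Bound}

A statistical query algorithm \citep{kearns} sees no observations. It submits functions $\zeta$ with $|\zeta|\le1$, and receives numbers within a tolerance $\gamma$ of $\sum_yP\zeta$. It must succeed for all answers that respect this tolerance. By the last assertion of Theorem \ref{thm:main}, our algorithm is of this kind.

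\begin{Thm}\label{thm:lower}
For all integers $\Delta\ge1$ and $\ell\ge4$, there is an architecture on binary variables, of depth $\Delta$ and size $s=3\cdot4^\ell\ell^{\Delta-1}$, with the following property. Suppose that an algorithm makes at most $k$ queries of tolerance $\gamma$ and, for every network with this architecture, attains $L_1$ error less than $1/2$ with probability at least $1/2$. Then
\[
k\gamma^{-2}+1\ \ge\ \tfrac12\,2^{\ell^{\Delta+1}/2}.
\]
\end{Thm}

The proof, in Appendix C, embeds a family of parities in the network and applies the counting argument of \citet{blum}. For fixed $\Delta$ we have $\ell=\Theta(\log s)$. Hence, for fixed $\Delta$ and $\eps$, the worst case statistical query complexity of the problem, measured by $\max(k,1/\gamma)$, is
\[
\exp\{\Theta(\log^{\Delta+1}s)\}.
\]

\section{Applications}

\subsection{Latent Tree Models}

Consider a given rooted tree of height $\Delta$. Its $n$ leaves are observed, and its internal nodes are latent variables with at most $k$ states. Each variable is drawn from an arbitrary transition matrix given its parent. Multilevel latent class models with discrete latent variables \citep{vermunt} have this form.

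For each latent node and each of its states, introduce a product node representing the law of the observed descendants given that state. Its factors are leaves for the observed children, and sums over states for the latent children. With a final sum at the root, this is a network of depth $\Delta$ and size $O(\Delta nk^2+b)$. For fixed $\Delta$, Theorem \ref{thm:main} learns the observed law in time $\exp[O\{\log^{\Delta+1}(nbk/\eps)\}]$. The transition matrices may be singular, and $k$ may exceed $b$.

\subsection{Nested Tucker Models}

More generally, suppose that the labels of the children of a node are drawn jointly from a nonnegative core tensor, given the label of that node. Assign a product node to every combination of child labels that the model permits, and a sum node to every parent label. The resulting network has size polynomial in the description of the model and depth at most the height of the tree. Theorem \ref{thm:main} therefore applies to nested nonnegative Tucker models of bounded height, with no condition on the values in their cores.

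\section{Discussion}

Given the architecture, bounded depth is enough for quasi-polynomial learning of sum-product networks. Each additional layer of products multiplies the exponent by a logarithm, and for statistical query algorithms this cost is necessary.

The result has several limits. The estimate can be evaluated and sampled, but it is not a network with the original architecture. The number of observations is quasi-polynomial, and the constants are far too large for practical use. The lower bound does not apply to algorithms outside the statistical query model. Finally, the method uses the partition at each product node. We do not know whether quasi-polynomial time suffices when these partitions are unknown.

\section*{Appendix}
\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\section{Proof of Theorem 1}

We call an estimate \emph{accurate} if it meets the tolerance prescribed in Section 3. Appendix B shows that all estimates are accurate except with probability $\eps/2$. The lemmas below concern runs in which they are.

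\begin{Lem}\label{lem:reweight}
For any distribution $P$, the routine R1--R3 stops after at most $4B^4\log(1+B^2)$ updates. Its output satisfies $\|f\|_1\le2$ and $\nu\le f\le(1+B^2)\nu$. Moreover, for every $c$ and $g=c\tr\Phi$,
\begin{equation}\label{eq:dom}
\sum_xP\,(g/f)^2\le2\|g\|_f^2+8\tau|c|^2 .
\end{equation}
\end{Lem}

\begin{proof}
At termination, $A\preceq\wh A+I\preceq2\wh H+6I\preceq2H+8I$. Evaluating this at the vector $\tau^{1/2}c$ gives (\ref{eq:dom}).

At an update, $a\ge c\tr Hc+1$ and $c\tr Ac\ge2c\tr\wh Hc+4=2a$. The first inequality gives $\|\sigma'\|_1\le1$ and $0\le\sigma'\le B^2\nu$. By convexity, $\sigma$ always satisfies the same bounds, which proves the bounds on $f$.

Put $u=(\sigma'-\sigma)/f$ and $\kappa=1/(2B^4)$. Then $-1\le u\le B^2$, and $\sum Pu\ge c\tr Ac/a-1\ge1$. The update multiplies $f$ by $1+\kappa u$. Since $\log(1+z)\ge z-z^2$ for $z\ge-1/2$, the quantity $\sum P\log(f/\nu)$ increases by at least $\kappa-\kappa^2B^4=\kappa/2$. It starts at zero and never exceeds $\log(1+B^2)$.
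\end{proof}

The next lemma truncates the orthogonal decomposition of \citet{hoeffding}.

\begin{Lem}\label{lem:sparse}
Let $p=p_1\otimes\dots\otimes p_t$ be a product of distributions, with $t\le m$, and let $q$ be an anchor with $\|p\|_q^2\le N$. Suppose that $g_j=c_j\tr\Phi_j$ satisfies $|c_j|\le1$ and $\|p_j-g_j\|_{q_j}\le\xi$ for every $j$, where $t\xi\le1$. Then some core $\lambda$ satisfies
\[
|\lambda|\le N(6m)^d,\qquad \|p-\lambda\tr\Psi_q\|_q\le8N^2(t\xi+2^{-d/2}).
\]
\end{Lem}

\begin{proof}
Put $Z_j=\|q_j\|_1$, $Z=\prod_jZ_j$, $\bar q_j=q_j/Z_j$ and $\bar q=q/Z$. In this proof, unmarked norms are taken with respect to $\bar q_j$ or $\bar q$. We have $\|p_j\|\ge1$ and $1\le\|p\|^2=Z\|p\|_q^2\le ZN$. Hence $1/N\le Z\le1$ and $\|p\|^2\le N$.

The function $\bar q_j$ is a unit vector, and its inner product with any function is the sum of that function. Let $\beta_j=\sum_zg_j(z)$, so that $|\beta_j-1|\le\xi\le1$. Then $r_j=g_j-\beta_j\bar q_j$ is orthogonal to $\bar q_j$. Also, $p_j-\bar q_j-r_j$ is the component of $p_j-g_j$ orthogonal to $\bar q_j$, and so has norm at most $\xi$. For $g'=\bigotimes_j(\bar q_j+r_j)$, expanding the product gives
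\[
\|p-g'\|\le\|p\|\{(1+\xi)^t-1\}\le2t\xi\sqrt N,\qquad \|g'\|^2\le(1+\xi)^{2t}N\le8N .
\]

Write $g'=\sum_Jg_J$, where $J$ ranges over subsets of $\{1,\dots,t\}$ and $g_J$ has the factor $r_j$ for $j\in J$ and $\bar q_j$ otherwise. These terms are mutually orthogonal. For $g=\sum_{|J|\le d}g_J$,
\[
\|g'-g\|^2=\sum_{|J|>d}\prod_{j\in J}\|r_j\|^2\le2^{-d}\prod_j(1+2\|r_j\|^2)\le2^{-d}\prod_j(1+\|r_j\|^2)^2=2^{-d}\|g'\|^4 .
\]
Therefore $\|p-g\|_q=Z^{-1/2}\|p-g\|\le\sqrt N\,(2t\xi\sqrt N+8N2^{-d/2})$, which implies the error bound.

In terms of $(q_j,\Phi_j)$, the functions $\bar q_j$ and $r_j$ have coefficient vectors of norm at most $1/Z_j$ and $3/Z_j$. Thus each $g_J$ with $|J|\le d$ equals $\lambda_J\tr\Psi_q$ for some $|\lambda_J|\le3^dN$. There are at most $(t+1)^d\le(2m)^d$ such sets $J$.
\end{proof}

The third lemma shows why the transition probabilities of $f$ supply good anchors. Its constants do not depend on the dimension of the frame or on the quality of the previous anchors. Write $q^x=\bigotimes_jq_j^x$.

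\begin{Lem}\label{lem:renew}
Let $p=p_1\otimes\dots\otimes p_t$ be a product of distributions with $P\ge wp$. Let $f>0$ satisfy $\|f\|_1\le2$. Suppose that some function $g$ satisfies
\[
\|p-g\|_f\le1/8,\qquad \sum_xP\,(g/f)^2\le2\|g\|_f^2+8 .
\]
Then the point $X$ of a regular draw for $f$ satisfies $\|p\|^2_{q^X}\le8K$ with probability at least $1/(128K^4)$.
\end{Lem}

\begin{proof}
Let $V=\|p\|_f^2$, so that $V\ge1/2$, and let $G=\{x:|g-p|\le p/2\}$. Off $G$ we have $p\le2|p-g|$, whence $\sum_{G^c}p^2/f\le1/16$. On $G$ we have $p\le2g$, whence
\[
\sum_Gp^3/f^2\le\frac4w\sum_xP\,(g/f)^2\le\frac4w(4V+9)\le\frac{88V}w .
\]
For every $k>0$, it follows that
\begin{equation}\label{eq:tail}
\sum_{p>kf}p^2/f\le\frac1{16}+\frac{88V}{wk}.
\end{equation}
The remaining points contribute at most $k$ to $V$. Taking $k=176/w$ gives $V\le176/w+1/16+V/2$, and so $V\le353/w$. Taking $k=K$ in (\ref{eq:tail}) then gives $\sum_{p>Kf}p^2/f\le1/8$.

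Put $N_x=\|p\|^2_{q^x}\ge1$. Since $\prod_jq_j^x(x_j)=f(x)/\|f\|_1$,
\begin{equation}\label{eq:identity}
\|f\|_1\sum_x\frac{p(x)^2}{f(x)N_x}=\sum_x\prod_{j=1}^t\frac{p_j(x_j)^2}{q_j^x(x_j)\,\|p_j\|^2_{q_j^x}}=1 .
\end{equation}
The last equality holds because $q^x_j$ depends only on $x_1,\dots,x_{j-1}$, and the $j$th factor sums to one over $x_j$.

Thus $\sum_xp^2/(fN_x)\ge1/2$. Points with $p>Kf$ contribute at most $1/8$. Points with $p\le Kf$ and $N_x>8K$ also contribute at most $1/8$. All other points lie in $U=\{x:N_x\le8K\}$ and satisfy $p^2/(fN_x)\le K^2f$. Hence $\sum_Uf\ge1/(4K^2)$. Finally, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_Uf\Big)^2=[E\{W1(X\in U)\}]^2\le EW^2\,\Pr(X\in U)\le8\Pr(X\in U).\qedhere
\]
\end{proof}

\begin{Lem}\label{lem:product}
Let $p=p_1\otimes\dots\otimes p_m$ satisfy $P\ge wp$, and let each frame $(\nu_j,\Phi_j)$ $(R,\delta)$-cover $p_j$. Suppose that $\delta'=R^7(\delta+2^{-d/2})\le1/8$. Then the probability that all estimates are accurate and $\cF(\cL_m)$ fails to $(R/s,\delta')$-cover $p$ is at most $m\eps/(4s)$.
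\end{Lem}

\begin{proof}
Write $p_{1:t}=p_1\otimes\dots\otimes p_t$. We first show that, for a list $\cL$ of $M$ anchors on $t$ blocks,
\begin{equation}\label{eq:list}
\min_{q\in\cL}\|p_{1:t}\|_q^2\le N\le R^2\quad\Longrightarrow\quad\cF(\cL)\ \ (MN,\delta')\text{-covers }p_{1:t}.
\end{equation}
Let $q$ attain the minimum. By (\ref{eq:anchor}), Lemma \ref{lem:sparse} applies with $\xi=\sqrt{8m}\,\delta$ and with $R^2$ in place of $N$. The condition $t\xi\le1$ follows from $R^7\delta\le1/8$. The scaling in $\cF(\cL)$ reduces the norm of the core to at most one. The average of the anchors is at least $q/M$, so replacing $q$ by this average multiplies norms by at most $\sqrt M$. The error is therefore at most
\[
8\sqrt M\,R^4\,(m\sqrt{8m}\,\delta+2^{-d/2})\le24R^6(\delta+2^{-d/2})\le\delta' .
\]
This proves (\ref{eq:list}).

Call $\cL_t$ good if it contains an anchor with $\|p_{1:t}\|_q^2\le N_1$. The list $\cL_0$ is good. If $\cL_{t-1}$ is good, Step 1 produces an anchor with $\|p_{1:t}\|^2_q\le N_1R\le R^2$. By (\ref{eq:list}), the inequality $f\ge\nu$, and Lemma \ref{lem:reweight}, there is a function $g$ satisfying the hypotheses of Lemma \ref{lem:renew}. The inequality $P\ge wp_{1:t}$ follows by marginalization. Hence, except with probability $\exp\{-M/(128K^4)\}\le\eps/(4s)$, Step 3 draws a point with $\|p_{1:t}\|^2_{q^x}\le8K$.

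For this point, (\ref{eq:renew}) gives $1/q_j\le\alpha^5/q_j^x+1/(mR\nu_j)$. Consequently
\[
\|p_j\|_{q_j}^2\le\alpha^5\|p_j\|^2_{q_j^x}+1/m\le\alpha^6\|p_j\|^2_{q_j^x}.
\]
Multiplying over $j$ yields $\|p_{1:t}\|_q^2\le8e^6K\le N_1$, so $\cL_t$ is good. A union bound over the stages, followed by (\ref{eq:list}) with $N=N_1$, completes the proof.
\end{proof}

\begin{proof}[Proof of the error bound in Theorem \ref{thm:main}]
\emph{Removing small weights.} A draw from $P_0$ can be generated as follows. Independently at every sum node, select one outgoing edge according to the weights. Starting at the root, follow the selected edge at sum nodes and all edges at product nodes. Two such paths can separate only at a product node, after which their scopes are disjoint. The nodes reached therefore form a tree with one leaf for each variable. Draw the variables independently from these leaves.

Let $P_1$ be the law obtained by conditioning on the event that no edge of weight less than $\theta$ is selected. This event has probability at least $1-s\theta$, so
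\[
P_0\ge(1-\eps_0^2)P_1,\qquad P\ge P_1/4 .
\]
The law $P_1$ is generated by the network in which those weights are set to zero and the others are renormalized. From now on, $p_v$ and $a_{vu}$ refer to this network.

Call a node \emph{live} if a path of retained edges leads to it from the root. Such a path has at most $\Delta+1$ sum nodes, so it is followed with probability at least $\theta^{\Delta+1}$. Given that a fixed path to $v$ is followed, the variables in $S_v$ have law $p_v$. Thus $P\ge wp_v$ on $S_v$ for every live node $v$.

\emph{Induction through the network.} The level of a node is the largest number of product nodes on a path starting there. Put $\delta_l=2^{-d/2}R^{9l}$, so that $\delta_l\le\eps_0$ for $l\le\Delta$. We claim that the frame of a live node of level $l$ covers its distribution with parameters
\[
(R/s,\ \delta_l/\sqrt s)\ \text{ for leaves and product nodes},\qquad (R,\ \delta_l)\ \text{ for sum nodes}.
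\]

At a leaf the representation is exact, and $\|p_v\|_\nu^2\le b\le R/s$. At a sum node, the children of positive weight are live leaves or live product nodes. We have $\nu\ge\nu_u/s$, and the coefficient vector $(a_{vu}c_u)_u$ has norm at most one. The triangle inequality gives the claim. At a product node, all children are live and have level at most $l-1$. Lemma \ref{lem:product} applies with $\delta=\delta_{l-1}$, and $\delta'\le2R^7\delta_{l-1}\le\delta_l/\sqrt s\le1/8$.

The product nodes have at most $s$ outgoing edges in total. Hence the exceptional events in Lemma \ref{lem:product} have total probability at most $\eps/4$. Including inaccurate estimates, the frame at the root $(R,\eps_0)$-covers $P_1$ except with probability less than $\eps$.

\emph{The final estimate.} Put $P'=(1-\eta)(1-\eps_0^2)P_1$. Both $P-P'$ and $P_0-P'$ are nonnegative and have mass $\eta'\le\eta+\eps_0^2$. Rescaling the approximation of $P_1$ gives $g^*=(c^*)\tr\Phi$ with $|c^*|\le1$ and $\|P'-g^*\|_f\le\|P'-g^*\|_\nu\le\eps_0$.

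Let $c=c^\circ-c^*$, $u=c\tr\Phi$ and $\Gamma^2=\|u\|_f^2+\tau|c|^2$. The normal equations for (\ref{eq:ridge}) give
\[
\Gamma^2=\sum_x(P'-g^*)\frac uf+\sum_x(P-P')\frac uf-\tau c\tr c^* .
\]
The first and third terms are each at most $\eps_0\Gamma$ in absolute value. By the Cauchy--Schwarz inequality and (\ref{eq:dom}), the second is at most
\[
\Big\{\eta'\sum_xP\,(u/f)^2\Big\}^{1/2}\le\sqrt{8\eta'}\,\Gamma .
\]
Therefore $\Gamma\le2\eps_0+\sqrt{8\eta'}$ and $\|u\|_1\le\sqrt2\,\Gamma\le7\eps_0+4\sqrt\eta$. It follows that
\[
\|\wh c\,\tr\Phi-P_0\|_1\le\eps_0+\|u\|_1+\|g^*-P'\|_1+\eta'\le10\eps_0+5\sqrt\eta .
\]
Taking the positive part cannot increase this error, so $\|\wh P-P_0\|_1\le11\eps_0+5\sqrt\eta$. Normalizing $\wh P$ at most doubles the bound. The law of the sampler is within $L_1$ distance $E\big|W/\|\wh P\|_1-1\big|\le\eps_0$ of the normalized function. Its error is thus at most $23\eps_0+10\sqrt\eta$, as required.
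\end{proof}

\section{Monte Carlo Steps and Running Time}

We use four standard facts about weighted draws, as in nested importance sampling \citep{naesseth}.

\begin{enumerate}
\item[(a)] \emph{Pooling.} Given independent weighted draws $(X_i,W_i)$ for functions $\phi_i$, choose $i$ with probability proportional to $W_i$, or arbitrarily if all weights vanish. Then $(X_i,\sum_{i'}W_{i'})$ is a weighted draw for $\sum_i\phi_i$, and it is regular if the inputs are. Pooling $k$ draws for $\phi$, each with its weight divided by $k$, divides the variance of the weight by $k$.

\item[(b)] \emph{Products.} For each of at most $m$ factors, pool $2m$ regular draws in this way. Concatenate the points and multiply the weights. The result is a regular draw for the tensor product, since $\{1+1/(2m)\}^m<2$.

\item[(c)] \emph{Change of function.} Suppose that $a\le\phi'/\phi\le aB$ for some $a>0$. Multiplying the weight of a regular draw for $\phi$ by $\phi'(X)/\phi(X)$ gives a weighted draw for $\phi'$, with second moment at most $2B^2\|\phi'\|_1^2$. Pooling $\lceil2B^2\rceil$ such draws gives a regular one.

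\item[(d)] \emph{Sums.} If $|\zeta|\le B$, a median of means of $O\{B^2\xi^{-2}\log(1/\beta)\}$ independent values $W\zeta(X)$ from regular draws estimates $\sum\phi\zeta$ within $\xi\|\phi\|_1$, except with probability $\beta$.
\end{enumerate}

Say that a frame has \emph{complexity} at most $B$ if its dimension is at most $B$, if $|\Phi|\le B\nu$, and if an evaluation of $(\nu,\Phi)$ and a regular draw for $\nu$ each cost at most $B$ operations. Leaves have complexity $O(b)$. If the children of a sum node have complexity at most $B\ge R$, the node has complexity $B^{O(1)}$ by (a). We now show that, under the same assumption, a product node is processed in time $B^{O(d)}$ and receives a frame of complexity $B^{O(d)}$. This holds whether or not the node is live, and all implied constants are absolute.

\emph{Size of the frames.} The vector (\ref{eq:sparse}) has at most $(1+mB)^d$ entries. By (\ref{eq:anchor}), each is bounded in absolute value by $(8mB)^dq$. At every stage, the dimension of the frame and the bound on $|\Phi|/\nu$ are therefore $B^{O(d)}$. By Lemma \ref{lem:reweight}, so are the number of updates in Step 2 and the bound on $\rho=f/\nu\ge1$. Each entry of $A$ is the expectation under $P$ of a function bounded by $B^{O(d)}$, and is estimated from fresh observations. Each entry of $H$ is estimated by (d) with $\phi=\nu$.

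\emph{Transition probabilities.} For $0\le j\le t$, let $F_j$ be the sum of $f$ over blocks $j+1,\dots,t$. For a drawn point $x$ and $j\ge1$,
\[
F_j(x_{1:j-1},z)=\frac1M\sum_q q_{1:j}(x_{1:j-1},z)\sum_{x'}q_{j+1:t}(x')\,\rho(x_{1:j-1},z,x'),
\]
where $q$ ranges over the list formed in Step 1. The constant $F_0$ has the analogous expression, and $F_t=f$.

Since $\rho\ge1$, each inner sum is at least $\|q_{j+1:t}\|_1$. Fact (d), with $\xi=1/(2m)$, therefore estimates it within a factor $\alpha$. We store the draws used and reuse them for every $z\in\Y_j$. A union bound over $z$ costs only $\log|\Y_j|\le n\log b$ in the term $\log(1/\beta)$. Thus $B^{O(d)}$ stored draws define a fixed function $\wh F_j(x_{1:j-1},\cdot)$ that is everywhere within a factor $\alpha$ of $F_j(x_{1:j-1},\cdot)$. We take
\[
\wh q_j(z)=\wh F_j(x_{1:j-1},z)/\wh F_{j-1}(x_{1:j-1}).
\]

\emph{Cost of evaluation.} The anchors of one stage are defined through those of the preceding stage, so we must check that their cost does not multiply from stage to stage. Define the \emph{record} of $z\in\Y_j$ to consist of $\nu_j(z)$, $\Phi_j(z)$, and the values $q_j(z)$ for all anchors in the current list. The value of $f$ at a point can be computed from the records of its blocks in $B^{O(d)}$ operations, by replaying the updates R3.

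In the formula for $\wh q_j(z)$, all blocks other than $j$ are held at stored points. Their records are computed once and stored as well. The next record of $z$ is therefore obtained from its current record and stored numbers in $B^{O(d)}$ operations. These costs add over the $m$ stages, so any evaluation costs $B^{O(d)}$.

\emph{Cost of draws.} By (\ref{eq:anchor}) and (c), a regular draw for any $q_j$ is obtained directly from draws for $\nu_j$. It uses no sampler from an earlier stage. Facts (b), (a) and (c) then give regular draws for products of the $q_j$, for $\nu$, and for $f$, each in time $B^{O(d)}$.

\emph{Failure probabilities.} A stage involves at most $B^{O(d)}b^n$ scalar estimates, counting every $z$ separately. Since the cost depends only logarithmically on the failure probability, all of them can be made accurate except with probability $\eps/(4s)$, still in time $B^{O(d)}$. This proves the assertion for product nodes. The whole network has at most $s$ stages.

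\emph{The final step.} Let the root frame have complexity at most $B\ge R$. The matrix inverted in (\ref{eq:ridge}) has all eigenvalues at least $\tau$, and the vector has norm at most $B$. Entrywise precision $(\tau/B)^{O(1)}$ therefore yields $\wh c$, in time $B^{O(1)}$. We allow this step, including its reweighting, failure probability $\eps/4$. As $|c^\circ|\le B/\tau$, we have $\eps_0\nu\le\wh P\le B^{O(1)}\nu$. Facts (c) and (a) provide the sampler.

In total, all estimates are accurate except with probability $\eps/2$. Each layer of products multiplies the logarithm of the complexity by $O(d)$. Hence the logarithms of the running time, the number of observations, the number of expectations and their inverse precision are all at most $(C'd)^\Delta\log R$, for an absolute constant $C'$. A run that exceeds this budget contains an inaccurate estimate and is stopped. Substituting the values of $d$ and $R$ gives the bound $T$ and completes the proof of Theorem \ref{thm:main}.\qed

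\section{Proof of Theorem 2}

Divide $n=2^\ell\ell^{\Delta-1}$ bits into $\ell^{\Delta-1}$ groups of $2^\ell$ bits. Place the groups at the bottom of a complete $\ell$-ary tree of height $\Delta-1$. At each vertex of this tree, introduce a product node for every pattern in $\{0,1\}^\ell$. Add two sum nodes, which average the even and the odd patterns respectively. At a bottom vertex, each product node has one leaf for every bit in the group. At any other vertex, the product node for a pattern takes, from the $i$th child vertex, the sum node whose parity is the $i$th entry of the pattern. The root is the even sum node at the top, and unreachable nodes are deleted. This architecture has depth $\Delta$ and size at most $3\cdot4^\ell\ell^{\Delta-1}$.

Let $S$ contain exactly $\ell$ bits from each group. In a bottom product node, fix those $\ell$ bits at the node's pattern and make the other bits uniform. By induction, each sum node is uniform on the assignments to its scope for which the bits in $S$ have the prescribed parity. The root therefore has distribution
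\[
P_S(y)=2^{-n}\{1+\chi_S(y)\},\qquad \chi_S(y)=(-1)^{\sum_{i\in S}y_i}.
\]
Any two of these distributions are at $L_1$ distance $1$. Their number is
\[
L=\binom{2^\ell}{\ell}^{\ell^{\Delta-1}}\ge(2^\ell/\ell)^{\ell^\Delta}\ge2^{\ell^{\Delta+1}/2}.
\]

Let the oracle answer with the expectation under the uniform distribution whenever that answer is within tolerance, and with the exact expectation otherwise. Fix the random choices of the algorithm, and consider the run in which all answers are the uniform expectations. For a query $\zeta$, Parseval's identity gives $\sum_S(2^{-n}\sum_y\zeta\chi_S)^2\le1$. The uniform answer is thus inadmissible for at most $\gamma^{-2}$ sets $S$.

For all but $k\gamma^{-2}$ sets, the algorithm follows this same run and returns the same output. That output is at distance less than $1/2$ from at most one $P_S$. Hence the algorithm succeeds for at most $k\gamma^{-2}+1$ sets. Averaging over its random choices gives $k\gamma^{-2}+1\ge L/2$.\qed

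\end{document}
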